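\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}

\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Hm}{{\mathcal H}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Lf}{{\mathcal L}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Neumann conditions on a set of given area: the flat disc is the worst crack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how strongly a conductor can be perturbed by a homogeneous Neumann condition imposed on a set of given area. In the first part, we prove that in every dimension $d\ge2$ the flat disc orthogonal to the applied field is the unique maximizer of the polarization (the released energy, or virtual mass) among all compact sets of given $(d-1)$-dimensional Hausdorff measure. The competing sets need not be flat, smooth or connected. In functional terms, we find the best constant in the inequality
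$|\int\nabla u|^2\le c_d\,\Hm^{d-1}(J_u)^{d/(d-1)}\int|\nabla u|^2$
for special functions of bounded variation. In the second part, we turn to the conductivity equation with mixed boundary conditions. We compute the largest first order change in the compliance that a small insulating set, inside the domain or on its boundary, can cause. We also obtain the optimal lower bound for the area of a crack in terms of one measurement with a uniform field.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{General setting of the problem}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent A small defect in a conducting body changes the voltage potential by a small amount. Asymptotic analysis expresses this change in terms of the background field and of a coefficient attached to the defect. In applications, however, the shape of the defect is rarely known. To certify a structure, or to infer the size of a defect from a measurement, one needs the largest value of this coefficient among all defects of a given size. For inhomogeneities with finite contrast, measured by their volume, Capdeboscq and Vogelius found both the general expansion \cite{CV1} and the optimal bounds \cite{CV2}. Such bounds say nothing about perfectly insulating sets of zero volume, whose natural size is their area. The present article solves the extremal problem for these sets.

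Let $\Omega\subset\R^d$, $d\ge2$, be a smooth bounded domain. Its boundary is split into two disjoint open Lipschitz regions $\Gamma_D\ne\emptyset$ and $\Gamma_N$, with interface $\Sigma$. Given a positive conductivity $\gamma\in C^\infty(\overline\Omega)$ and a smooth source $f$, we compare the solutions of
\begin{equation}\label{eq.pb}
\left\{\begin{array}{cl}
-\dv(\gamma\nabla u_0)=f&\text{in }\Omega,\\
u_0=0&\text{on }\Gamma_D,\\
\gamma\frac{\partial u_0}{\partial\nu}=0&\text{on }\Gamma_N,
\end{array}\right.
\qquad\text{and}\qquad
\left\{\begin{array}{cl}
-\dv(\gamma\nabla u_\e)=f&\text{in }\Omega\setminus\omega_\e,\\
u_\e=0&\text{on }\Gamma_D\setminus\omega_\e,\\
\gamma\frac{\partial u_\e}{\partial\nu}=0&\text{on }\Gamma_N\cup\omega_\e.
\end{array}\right.
\end{equation}
Here $\omega_\e\subset\overline\Omega$ is a compact set of small area. The part of $\omega_\e$ on $\Gamma_D$ changes the type of the boundary condition, and the part inside $\Omega$ is an insulating crack.

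The case $\omega_\e\subset\Gamma_D$ was studied by Bonnetier, Dapogny and Vogelius \cite{BDV}, whose work is our starting point. They showed that $u_\e-u_0$ is governed by a ``Neumann capacity'' of $\omega_\e$, computed the first order term for a small disc, and looked for geometric upper bounds for this capacity. Robin perturbations were recently treated in \cite{BDM}. For a general compact set $K\subset\R^d$ of finite area, the corresponding scale invariant quantity is the \emph{polarization tensor}. It is the non negative symmetric matrix defined by
\begin{equation}\label{eq.M}
M(K)\xi\cdot\xi=\sup\left\{\int_{\R^d\setminus K}\big(2\xi\cdot\nabla u-|\nabla u|^2\big)\dd x,\quad u\in H^1(\R^d\setminus K)\text{ with bounded support}\right\}.
\end{equation}
This number is the energy released when the crack $K$ opens in the uniform field $\xi$. In hydrodynamics it is the virtual mass of the sheet $K$ moving with velocity $\xi$, enclosed fluid included \cite{SS}.

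Our main result, Theorem \ref{th.main}, is the isoperimetric inequality
\begin{equation}\label{eq.main}
M(K)\xi\cdot\xi\ \le\ c_d\,\Hm^{d-1}(K)^{\frac d{d-1}}\,|\xi|^2,
\end{equation}
with equality only for flat discs orthogonal to $\xi$, up to null sets. If $b_{d-1}$ is the volume of the unit ball of $\R^{d-1}$, then
\begin{equation}\label{eq.const}
c_d=\frac{m_d}{b_{d-1}^{d/(d-1)}},\qquad m_d=\frac{\pi^{\frac{d-1}2}\,\Gamma(\frac{d-1}2)}{\Gamma(\frac d2)\,\Gamma(\frac d2+1)};\qquad\text{in particular}\quad c_2=\frac\pi4,\quad c_3=\frac{8}{3\pi^{3/2}}.
\end{equation}
From \eqref{eq.main} we derive the exact worst case for the compliance in \eqref{eq.pb}, over all shapes and positions of $\omega_\e$ (Theorem \ref{th.worst}). We also derive an optimal estimate of the area of an unknown crack (Corollary \ref{cor.size}).

Two special cases of \eqref{eq.main} are classical. When $K$ lies in a hyperplane, it is the Saint-Venant inequality for $(-\Delta)^{1/2}$, which follows from symmetrization; see \cite{GNR} for its sharp quantitative form. When $K$ is a single planar arc, it follows from conformal mapping. The effect of symmetrization on the virtual mass of solids of revolution was studied by Payne and Weinstein \cite{PW}. In fracture mechanics, it is known that small planar cracks of general shape are not energetically favorable \cite{CGP,BFG}, but those results do not identify the best constant or the worst shape. To our knowledge, \eqref{eq.main} is new for general sets in every dimension. Already for $d=2$, it contains as a limiting case the theorem of Bonnet and David \cite{BD} that the cracktip minimizes the Mumford--Shah functional (Remark \ref{rem.tip}); a short proof of that theorem has just appeared in \cite{DDF}.

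We know of no rearrangement that flattens a crack. Instead, we prove that an extremal crack exists, and then show that it is connected, that it is a set of revolution, and that it meets its axis. A sharp estimate for a capacity in $\R^{d+2}$ then identifies it. Several of the ideas involved have a history. Connectedness rests on the harmonicity of the interaction between two pieces of a crack. This is the mechanism of Earnshaw's theorem, and a second variation form of it is the key step of Deangelis' solution of the planar Mumford--Shah conjecture \cite{Dea}. The use of bisecting hyperplanes to obtain symmetry follows Lopes \cite{Lopes} and Mari\c s \cite{Maris}. The passage from axisymmetric flows to capacities in two more dimensions comes from \cite{PW}. Our capacity estimate adapts Nevanlinna's proof of Beurling's projection theorem \cite[Ch.~3]{Ahlfors} to a Robin condition in the hyperbolic plane.

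The plan is the following. Section \ref{sec.prel} sets up the variational framework. Extremal cracks are constructed in Section \ref{sec.exist} and identified in Section \ref{sec.main}; the capacity estimate used there is proved in Section \ref{sec.cap}. Section \ref{sec.small} returns to problem \eqref{eq.pb}, and Section \ref{sec.concl} lists some open questions. The explicit formulas for the disc are recalled in Appendix \ref{app.disc}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminary material}\label{sec.prel}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent We write
$$n=d-1,\qquad p=\frac dn\in(1,2],\qquad \Hm=\Hm^{n}.$$
Points of $\R^d$ are denoted by $x=(x',z)\in\R^n\times\R$, and $r=|x'|$. The direction $e_d$ is called vertical, the \emph{axis} is the line $\{r=0\}$, and $\D_R=\{r\le R,\ z=0\}$. The open ball with center $x$ and radius $\rho$ is $B(x,\rho)$, and $B_\rho=B(0,\rho)$.

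\subsection{Potentials with jumps}\label{sec.sbv}

We refer to \cite{AFP} for the space $SBV$. The derivative of $u\in SBV_{\rm loc}$ is $Du=\nabla u\dd x+D^ju$, where $D^ju=[u]\,\nu\,\Hm|_{J_u}$. Here $J_u$ is the jump set, $\nu$ its unit normal and $[u]$ the jump. We use two standard facts.
\begin{itemize}
\item If $\|u_j\|_{L^\infty}$, $\|\nabla u_j\|_{L^2}$ and $\Hm(J_{u_j})$ are bounded, a subsequence converges in $L^1_{\rm loc}$ to some $u\in SBV_{\rm loc}$. Moreover $\nabla u_j\to\nabla u$ weakly in $L^2$, and $\Hm(J_u\cap O)\le\liminf\Hm(J_{u_j}\cap O)$ for every open set $O$ (Ambrosio's theorem, \cite[Th.~4.7 and 4.8]{AFP}).
\item Let $K$ be closed with $\Hm(K)<\infty$. A bounded function of $H^1_{\rm loc}(\R^d\setminus K)$ with square integrable gradient belongs to $SBV_{\rm loc}$, and $\Hm(J_u\setminus K)=0$ \cite[Prop.~4.4]{AFP}.
\end{itemize}

The \emph{crack} $K_u$ of $u$ is the support of the measure $\Hm|_{J_u}$. Let $\U$ be the space of bounded functions $u\in SBV_{\rm loc}(\R^d)$ such that $\nabla u\in L^2$, $\Hm(J_u)<\infty$, and $K_u$ is compact. For $u\in\U$ we set
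$$A(u)=\Hm(J_u),\qquad \ell(u)=-e_d\cdot D^ju(\R^d),\qquad F(u)=2\ell(u)-\int_{\R^d}|\nabla u|^2\dd x.$$
The rescaling $u\mapsto\e u(\cdot/\e)$ multiplies $A$ by $\e^n$ and $F$ by $\e^d$.

If $u$ has compact support, then $Du(\R^d)=0$, and so $\ell(u)=\int e_d\cdot\nabla u\dd x$. If $E$ is a smooth, compactly supported, divergence free field equal to $e_d$ on $K_u$, then $\int E\cdot{\rm d}Du=0$, and so
\begin{equation}\label{eq.E}
\ell(u)=\int_{\R^d}E\cdot\nabla u\dd x,\qquad F(u)\le\int_{\R^d}|E|^2\dd x.
\end{equation}
We always denote by $v=z-u$ the total potential associated with $u$. If $u,\tilde u\in\U$ coincide outside a compact set, then
\begin{equation}\label{eq.diff}
F(\tilde u)-F(u)=\int_{\R^d}\big(|\nabla v|^2-|\nabla\tilde v|^2\big)\dd x.
\end{equation}

Any $u\in\U$ can be replaced by a compactly supported function with the same jumps and almost the same value of $F$. Indeed, subtract the mean of $u$ over $B_{2R}\setminus B_R$, cut off in this annulus, and use Poincar\'e's inequality as $R\to\infty$. Since truncation reduces \eqref{eq.M} to bounded functions, we obtain
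\begin{equation}\label{eq.MF}
M(K)e_d\cdot e_d=\sup\{F(u),\ u\in\U,\ K_u\subset K\}.
\end{equation}
For the unit disc this supremum equals $m_d$; see Appendix \ref{app.disc}.

\subsection{Double layer potentials and translations}

The next lemma describes what happens when one piece of a crack is translated.

\begin{lemma}\label{lem.split}
Let $u\in\U$ satisfy $\dv(\nabla u)=0$ in $\R^d$.
\begin{enumerate}[(i)]
\item If $u$ is constant near infinity, then $F(u)\le0$.
\item Let $K_u$ be the disjoint union of two compact sets $K_1,K_2$. Then $u=u_1+u_2+{\rm const}$, where $u_i\in\U$, $D^ju_i=D^ju|_{K_i}$, $\dv(\nabla u_i)=0$, and $u_i=O(|x|^{1-d})$ at infinity. For $y$ in the open set $Y=\{y,\ (K_1+y)\cap K_2=\emptyset\}$, the function $u^y=u_1(\cdot-y)+u_2$ satisfies $A(u^y)=A(u)$ and
$$F(u^y)=F(u_1)+F(u_2)+2I(y),\qquad I(y)=\int_{K_2}\nabla u_1(x-y)\cdot{\rm d}D^ju_2(x).$$
The function $I$ is harmonic in $Y$, and $I(y)=O(|y|^{-d})$ at infinity.
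\end{enumerate}
\end{lemma}

\begin{proof}
A compactly supported, divergence free field has zero integral. Hence $\ell(u)=0$ in case (i).

For (ii), let $G$ be the fundamental solution of $-\Delta$, and let $u_i=-\dv(G*D^ju|_{K_i})$. Since $\Delta u=\dv D^ju$ in the sense of distributions, $u-u_1-u_2$ is harmonic in $\R^d$. It is bounded at infinity, hence constant. Thus $u_i$ is harmonic outside $K_i$ and differs from $u$ by a smooth function near $K_i$. This gives the stated properties of $u_i$.

The field $\Phi=\nabla u_1(\cdot-y)$ is divergence free in $\R^d$. Let $\chi$ be a compactly supported cut-off function equal to $1$ near $K_2$ and to $0$ near $K_1+y$. Then $\int\Phi\cdot{\rm d}D(\chi u_2)=0$, since $\Phi$ is smooth near $\supp\chi$. Also $\int\Phi\cdot\nabla((1-\chi)u_2)\dd x=0$, since $(1-\chi)u_2$ is smooth and decays. Therefore $\int\Phi\cdot\nabla u_2\dd x=-I(y)$, which is the formula for $F(u^y)$. The last assertion is clear from the expression of $I$.
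\end{proof}

\subsection{A density estimate}

Let $B$ be an open ball, and let $v\in SBV(B)$ satisfy $\nabla v\in L^2$ and $\Hm(J_v)<\infty$. We call $v$ a \emph{$\Lambda$-quasi-minimizer} if
$$\int_{B'}|\nabla v|^2\dd x+\Hm(J_v\cap B')\le\int_{B'}|\nabla\tilde v|^2\dd x+\Lambda\,\Hm(J_{\tilde v}\cap B')$$
for every closed ball $B'\subset B$ and every $\tilde v\in SBV(B)$ equal to $v$ outside $B'$. The following estimate is due to De Giorgi, Carriero and Leaci \cite{DCL} for $\Lambda=1$; for general $\Lambda$, see Bucur and Luckhaus \cite[\S3]{BL}. It is the only regularity result for free discontinuity problems that we use.

\begin{theorem}\label{th.density}
For every $\Lambda\ge1$ there is $\theta=\theta(d,\Lambda)>0$ with the following property. If $v$ is a $\Lambda$-quasi-minimizer in $B$, then $\Hm(J_v\cap B(x,\rho))\ge\theta\rho^n$ whenever $B(x,\rho)\subset B$ and $x$ lies in the support of $\Hm|_{J_v}$.
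\end{theorem}

The density of $J_v$ vanishes at $\Hm$-almost every point outside $J_v$. Hence this support coincides with $J_v$ up to an $\Hm$-null set.

\subsection{The capacity of a profile}

Let $\Pi=\{(r,z),\ r>0\}$. A compact set $P\subset\overline\Pi$ is the \emph{profile} of the set of revolution $\{(x',z)\in\R^d,\ (|x'|,z)\in P\}$. We also regard functions of $(r,z)$ as axisymmetric functions on $\R^{d+2}=\R^{d+1}\times\R$. We define
$$\capa(P)=\inf\left\{\int_\Pi r^d|\nabla w|^2\dd r\dd z,\quad w\in C_c^\infty(\R^{d+2})\text{ axisymmetric},\ w=1\text{ near }P\right\}.$$
Up to a constant factor, this is the Newtonian capacity of the set generated by $P$ in $\R^{d+2}$. In particular it is monotone and subadditive. Let $V$ be the space of axisymmetric functions in $\dot H^1(\R^{d+2})$. The infimum does not change if one allows all $w\in V$ with $w\ge1$ near $P$. By scaling and Appendix \ref{app.disc},
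\begin{equation}\label{eq.kappa}
\capa([0,R]\times\{0\})=\kappa R^d,\qquad\text{where }\kappa=\frac{n\,m_d}{b_n}.
\end{equation}

With a test function $w$ we associate the smooth field on $\R^d$
$$E_w=\Big(w+\frac rn\,\partial_rw\Big)e_d-\frac1n\,\partial_zw\ (x',0).$$
It is divergence free, and it equals $e_d$ on every open set where $w=1$. In particular, there are axisymmetric fields $E$ as in \eqref{eq.E} for every compact crack. We have
$$r^{n-1}|E_w|^2=\frac1n\,\partial_r(r^nw^2)+\frac{r^d}{n^2}|\nabla w|^2.$$
Integrating this identity and using \eqref{eq.E}, we obtain the following form of the correspondence used in \cite{PW}:
\begin{equation}\label{eq.PW}
F(u)\le\frac{b_n}n\,\capa(P)\qquad\text{if }u\in\U\text{ and }K_u\text{ is a set of revolution with profile }P.
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Existence of an extremal crack}\label{sec.exist}
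%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent In this section we show that the ratio $F/A^p$ has a maximum on $\U$. The difficulty is that a crack of unit area may have an arbitrarily large diameter.

\subsection{Some preliminary lemmas}

We first consider cracks confined to a compact set.

\begin{lemma}\label{lem.confined}
Let $C\subset\R^d$ be compact and let $a>0$. Then $F$ has a maximizer $u$ in $\{u\in\U,\ K_u\subset C,\ A(u)\le a\}$, and $\dv(\nabla u)=0$ in $\R^d$.
\end{lemma}

\begin{proof}
Let $C\subset B_R$, and let $u_j$ be a maximizing sequence. By \eqref{eq.E}, $\nabla u_j$ is bounded in $L^2$. Replace $u_j$ in $B_{3R}\setminus\overline{B_R}$ by the harmonic function with the same traces. After adding constants, we then have $|u_j|\le L$ on $\partial B_{2R}$, with $L$ independent of $j$. Next, truncate $u_j$ at the levels $\pm L$ outside $B_{2R}$, and truncate $v_j$ at the levels $\pm(L+2R)$ inside $B_{2R}$.

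None of these operations enlarges the jump set or decreases $F$; for the last one, use \eqref{eq.diff}. The new sequence is bounded in $L^\infty$, so Ambrosio's theorem and \eqref{eq.E} yield a maximizer. The equation follows by adding to it smooth functions with compact support.
\end{proof}

The second lemma brings distant pieces of a crack together.

\begin{lemma}\label{lem.merge}
Let $u\in\U$, and assume that $K_u$ is covered by finitely many open balls, the sum of whose radii is at most $R$. Then there is $\tilde u\in\U$ with $K_{\tilde u}\subset B_R$, $A(\tilde u)\le A(u)$ and $F(\tilde u)\ge F(u)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.confined} we may assume $\dv(\nabla u)=0$. We argue by induction on the number $k$ of balls $B^1,\dots,B^k$. For $k=1$ a translation suffices. If two of the closed balls intersect, we replace them by a single ball whose radius is the sum of their radii.

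Otherwise, apply Lemma \ref{lem.split} with $K_1=K_u\cap B^1$. Let $O$ be the connected component containing $0$ of the set
$$\big\{y,\ (\overline{B^1}+y)\cap\overline{B^i}=\emptyset\text{ for }i=2,\dots,k\big\}.$$
Then $\overline O\subset Y$ and $\partial O\neq\emptyset$. The function $I$ attains its supremum over $\overline O$. This is clear if $O$ is bounded. If it is not, then $I$ tends to $0$ at infinity and has zero mean over large spheres, being harmonic and $O(|y|^{-d})$; the claim follows again. By the maximum principle, there is $y\in\partial O$ with $I(y)\ge I(0)$. We replace $u$ by $u^y$ and $B^1$ by $B^1+y$. Now two of the closed balls intersect, and we are back in the previous case.
\end{proof}

The third lemma allows us to apply Theorem \ref{th.density} when the cost of a crack is a nonlinear function of a weighted area.

\begin{lemma}\label{lem.quasi}
Let $B$ be a ball of radius $s$, let $b:B\to[\frac12,2]$ be continuous, and let $q\in[1,3]$, $\mu>0$. Let $u\in\U$ satisfy $\int_{J_u\cap B}b\dd\Hm\le s^n$. Assume that, whenever $\tilde u\in\U$ equals $u$ outside a compact subset of $B$,
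$$F(\tilde u)-F(u)\le\mu\big((1+\delta)^q-1\big),\qquad\text{where }\delta=s^{-n}\Big(\int_{J_{\tilde u}\cap B}b\dd\Hm-\int_{J_u\cap B}b\dd\Hm\Big).$$
Then a positive multiple of $v$ is a $\Lambda$-quasi-minimizer in $B$, with $\Lambda$ depending only on $d$.
\end{lemma}

\begin{proof}
Let $\tilde v$ be a competitor with finite energy in a closed ball $B'\subset B$. By truncation we may take it bounded. Put $\alpha=s^{-n}\int_{J_v\cap B'}b\dd\Hm\le1$, and define $\tilde\alpha$ likewise. If $\tilde\alpha>C_0:=2\Hm(\partial B_1)$, we replace $\tilde v$ by $0$ in $B'$; this increases neither $\tilde\alpha$ nor the Dirichlet integral. We may thus assume $\tilde\alpha\le C_0$, and then
$$(1+\tilde\alpha-\alpha)^q-1\le(1-\alpha)^q-1+C\tilde\alpha\le C\tilde\alpha-\alpha,\qquad C=3(1+C_0)^2.$$
By \eqref{eq.diff}, $\int_{B'}|\nabla v|^2+\mu\alpha\le\int_{B'}|\nabla\tilde v|^2+C\mu\tilde\alpha$. Hence $(2s^n/\mu)^{1/2}v$ is a $4C$-quasi-minimizer.
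\end{proof}

\subsection{The existence result}

\begin{proposition}\label{prop.exist}
There is a constant $c^*\in(0,\infty)$ such that
\begin{equation}\label{eq.cstar}
F(u)\le c^*A(u)^p\qquad\text{for all }u\in\U,
\end{equation}
with equality for some $u$ with $A(u)>0$.
\end{proposition}

\begin{proof}
Let $\theta$ be the constant of Theorem \ref{th.density} for the value of $\Lambda$ in Lemma \ref{lem.quasi}, and let $R_0=12/\theta$. By Lemma \ref{lem.confined} we may define
$$c^*=\max\{F(u),\ u\in\U,\ K_u\subset\overline{B_{R_0}},\ A(u)\le1\}.$$
Small discs show that $c^*>0$. It suffices to prove \eqref{eq.cstar}, since a maximizer then achieves equality. We proceed in three steps.\medskip

\noindent\textit{Step 1. A penalized problem.} Let $\beta(x)=(1-|x|)^{-n}$ in $B_1$ and $\beta=+\infty$ elsewhere. Set $A_\beta(u)=\int_{J_u}\beta\dd\Hm$. For $t>0$, we maximize
$$F(u)-tA_\beta(u)^3=\int_{B_1}(1-|\nabla v|^2)\dd x-tA_\beta(u)^3$$
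among the functions $u\in\U$ that vanish outside $B_1$. We may truncate $v$ at the levels $\pm1$ in $B_1$. Since $\beta\ge1$ is lower semicontinuous, Ambrosio's theorem provides a maximizer $u_t$. Let $a_t=A_\beta(u_t)$ and $\rho=a_t^{1/n}$. Comparison with $0$ gives $ta_t^3\le|B_1|$, so $\rho\to0$ as $t\to\infty$.\medskip

\noindent\textit{Step 2. For large $t$, we have $F(u_t)\le c^*a_t^p$.} We may assume $a_t>0$. For $x\in B_1$, let $s(x)=\rho(1-|x|)$, so that $\beta(x)=a_ts(x)^{-n}$. If $t$ is large, Lemma \ref{lem.quasi} applies in each ball $B(x,s(x))$, with $b=\beta/\beta(x)$, $q=3$ and $\mu=ta_t^3$. Theorem \ref{th.density} gives
$$\int_{J_{u_t}\cap B(x,s(x))}\beta\dd\Hm\ge\frac\theta2\,a_t\qquad\text{for all }x\in K_{u_t}\cap B_1.$$
A disjoint family of such balls therefore has at most $2/\theta$ members. Since $\Hm(J_{u_t}\setminus B_1)=0$, Vitali's covering lemma shows that $K_{u_t}$ is covered by at most $2/\theta$ open balls of radius $6\rho$. Moreover $A(u_t)\le\rho^n$. Lemma \ref{lem.merge} and a rescaling give $F(u_t)\le c^*\rho^d=c^*a_t^p$.\medskip

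\noindent\textit{Step 3. Removal of the penalization.} It is enough to prove \eqref{eq.cstar} when $u$ has compact support and $A(u)>0$. Fix $\tau>0$. We use $\e u(\cdot/\e)$ as a competitor for $t=\tau\e^{d-3n}$, which tends to infinity as $\e\to0$. By Step 2,
$$\e^d\big(F(u)-\tau A(u)^3+o(1)\big)\le\max_{a\ge0}\,(c^*a^p-ta^3)=\e^d\max_{a\ge0}\,(c^*a^p-\tau a^3).$$
Since $p<3$, we can choose $\tau$ so that the last maximum is attained at $a=A(u)$. This gives \eqref{eq.cstar}.
\end{proof}

From now on, a function $u\in\U$ is called \emph{extremal} if $A(u)>0$ and $F(u)=c^*A(u)^p$. The example of the disc shows that $c^*\ge c_d$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The sharp inequality for the polarization of a crack}\label{sec.main}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Some properties of extremal cracks}

In this subsection $u$ is extremal, $K=K_u$, and $W$ is the unbounded component of $\R^d\setminus K$.

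Lemma \ref{lem.quasi} applies in every ball of radius $A(u)^{1/n}$, with $b=1$ and $q=p$. Hence $K$ coincides with $J_u$ up to a null set; it is rectifiable, and $\Hm(K)=A(u)$. Since $u$ maximizes $F-c^*A^p$, it follows from \eqref{eq.diff} that
\begin{equation}\label{eq.outer}
\int_{\R^d}\nabla v\cdot\nabla\varphi\dd x=0\qquad\text{for all compactly supported }\varphi\in\U\text{ with }K_\varphi\subset K.
\end{equation}
In particular $\dv(\nabla u)=0$ in $\R^d$, and $u$ is harmonic outside $K$. The variations $v\circ({\rm Id}+tX)^{-1}$, with $X\in C_c^\infty(\R^d;\R^d)$, give
\begin{equation}\label{eq.inner}
\int_{\R^d}\big(|\nabla v|^2\dv X-2\nabla v\cdot(\nabla X)\nabla v\big)\dd x+\lambda\int_K\big(\dv X-\nu\cdot(\nabla X)\nu\big)\dd\Hm=0,
\end{equation}
where $\lambda=pc^*A(u)^{p-1}>0$.

\begin{lemma}\label{lem.conn}
One has $K=\partial W$, and $\nabla v=0$ almost everywhere outside $W$. Moreover, $K$ is connected.
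\end{lemma}

\begin{proof}
Let $\tilde v=v\mathbf 1_W$. Then $\tilde u=z-\tilde v$ belongs to $\U$, its crack lies in $\partial W\subset K$, and $F(\tilde u)=F(u)+\int_{\R^d\setminus W}|\nabla v|^2$. By \eqref{eq.cstar}, this integral vanishes and $\Hm(K\setminus\partial W)=0$. Since $K$ is the support of $\Hm|_K$, we get $K=\partial W$.

Suppose now that $K$ is the disjoint union of two non empty compact sets $K_1,K_2$. Both have positive measure. In the notation of Lemma \ref{lem.split}, the harmonic function $I$ has a maximum at $0$, so it is constant near $0$. Thus $u^y$ is extremal for all small $y$.

Let $\zeta$ be smooth and supported near $K_2$. We write \eqref{eq.outer} with $\varphi=\zeta u_2$ for $u^y$ and for $u$, and subtract. This gives $\int\Phi_y\cdot\nabla(\zeta u_2)\dd x=0$, where $\Phi_y=\nabla u_1(\cdot-y)-\nabla u_1$. The field $\Phi_y$ is smooth and divergence free near $\supp\zeta$, and so
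$$\int_{K_2}\zeta\,[u]\,\Phi_y\cdot\nu\dd\Hm=0.$$
Hence $\Phi_y\cdot\nu=0$ almost everywhere on $K_2$. Letting $y$ range over a countable dense subset of a small ball, we find a point $x_0\in K_2$ and a unit vector $\nu_0$ such that $\nu_0\cdot\nabla u_1$ is constant near $x_0$.

Since $K_2\subset\partial W$, the set $K_2$ lies in the unbounded component $W_1$ of $\R^d\setminus K_1$. By analyticity and decay at infinity, $\nu_0\cdot\nabla u_1=0$ in $W_1$. So $u_1$ vanishes on all distant lines parallel to $\nu_0$, and therefore in $W_1$. It follows that $I(0)=0$, and that $F(u_1)\le0$ by Lemma \ref{lem.split}(i). Thus $F(u_2)\ge F(u)$, although $A(u_2)<A(u)$. This contradicts \eqref{eq.cstar}.
\end{proof}

Let $H$ be a hyperplane parallel to $e_d$, bounding the open half-spaces $H^\pm$. We say that $H$ \emph{bisects} $K$ if $\Hm(K\cap H^\pm)\le\frac12\Hm(K)$ for both signs. Every such hyperplane has a translate that bisects $K$. We denote by $u^\pm$ the function which equals $u$ in $H^\pm$ and is even with respect to $H$.

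\begin{lemma}\label{lem.refl}
If $H$ bisects $K$, then $u^+$ and $u^-$ are extremal, $\Hm(K\cap H)=0$, and $u^+=u=u^-$ outside a large ball.
\end{lemma}

\begin{proof}
The functions $u^\pm$ do not jump across $H$, so $A(u^\pm)=2\Hm(K\cap H^\pm)\le A(u)$. The set $K\cap H$ does not contribute to $\ell(u)$, because its normal is horizontal. Hence $F(u^+)+F(u^-)=2F(u)$. By \eqref{eq.cstar}, this forces $F(u^\pm)=F(u)$ and $A(u^\pm)=A(u)$, which gives the first two claims. Outside a large ball, $u$ and $u^\pm$ are harmonic and agree on an open set, so they agree there.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{th.main}
Let $d\ge2$, and let $c_d$ be given by \eqref{eq.const}.
\begin{enumerate}[(i)]
\item For every compact set $K\subset\R^d$ with $\Hm^{d-1}(K)<\infty$ and every $\xi\in\R^d$,
$$M(K)\xi\cdot\xi\le c_d\,\Hm^{d-1}(K)^{\frac d{d-1}}|\xi|^2.$$
If $\xi\ne0$ and $\Hm^{d-1}(K)>0$, equality holds if and only if $K$ is the union of a flat disc orthogonal to $\xi$ and of an $\Hm^{d-1}$-null set.
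\item For every compactly supported $u\in SBV(\R^d)$ with $\nabla u\in L^2$ and $\Hm^{d-1}(J_u)<\infty$,
\begin{equation}\label{eq.sbv}
\Big|\int_{\R^d}\nabla u\dd x\Big|^2\le c_d\,\Hm^{d-1}(J_u)^{\frac d{d-1}}\int_{\R^d}|\nabla u|^2\dd x,
\end{equation}
and the constant $c_d$ is optimal.
\end{enumerate}
\end{theorem}

\begin{proof}
We show that the crack of every extremal function is a horizontal disc. In Steps 1 to 3, $u$ is an extremal function which is even in each of the variables $x_1,\dots,x_n$, and $K=K_u$. If $d=2$, then $K$ is symmetric and connected, so it is a set of revolution which meets the axis. We therefore assume $d\ge3$ in Steps 1 and 2.\medskip

\noindent\textit{Step 1. The set $K$ is the crack of an axisymmetric extremal function.} The set $K$ is invariant under $x'\mapsto-x'$, so every hyperplane containing the axis bisects it. By Lemma \ref{lem.refl}, $u$ is axisymmetric outside a large ball. Let $R(x)=x_ie_j-x_je_i$, with $1\le i<j\le n$. The function $R\cdot\nabla v$ is analytic in $W$ and vanishes near infinity. With Lemma \ref{lem.conn}, this gives
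\begin{equation}\label{eq.Rv}
R\cdot\nabla v=0\quad\text{almost everywhere in }\R^d.
\end{equation}

We next determine the normal to $K$. At $\Hm$-almost every point $x\in K$, the following hold: $x$ is not on the axis; $K$ has the approximate tangent plane $\nu(x)^\perp$; $x$ is a Lebesgue point of $\nu\otimes\nu$; and $\int_{B(x,\rho)}|\nabla v|^2=o(\rho^n)$. Fix such a point, and write $\nu=\nu(x)$. Let $a$ be a unit vector orthogonal to the meridian plane spanned by $x$ and $e_d$. We claim that
\begin{equation}\label{eq.normal}
a\cdot\nu\in\{-1,0,1\}.
\end{equation}
Assume the contrary. The hyperplane $H=a^\perp$ contains $x$ and the axis, so $u^+$ is extremal. We apply \eqref{eq.inner} to $u^+$, with
$$X(y)=\zeta\Big(\frac{y-x}\rho\Big)\,b,\qquad b=\nu-(a\cdot\nu)a\in H,$$
where $\zeta\ge0$ is a radial test function with $\zeta(0)>0$. The two half-spaces contribute equally, and the volume integral is $o(\rho^{n-1})$. Dividing by $\rho^{n-1}$ and letting $\rho\to0$, we find that the tangential divergence of $\zeta b$ has zero integral over the half-plane $\nu^\perp\cap\{y\cdot a>0\}$. By the divergence theorem, $b$ is orthogonal to the conormal direction $a-(a\cdot\nu)\nu$ of this half-plane. But
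$$b\cdot\big(a-(a\cdot\nu)\nu\big)=-(a\cdot\nu)\big(1-(a\cdot\nu)^2\big)\ne0.$$
This proves \eqref{eq.normal}.

Let $K'$ be the set of points of $K$ where $\nu$ lies in the meridian plane. If $d\ge4$, the vectors $a$ form a connected sphere, on which $a\cdot\nu$ is odd. Then \eqref{eq.normal} gives $a\cdot\nu=0$, and $\Hm(K\setminus K')=0$. If $d=3$, then \eqref{eq.normal} says that $\nu$ is parallel to $R$ almost everywhere on $K\setminus K'$.

Now take $X=\zeta R$ in \eqref{eq.inner}, for an arbitrary test function $\zeta$. The matrix $\nabla R$ is antisymmetric, so the surface integrand is $R\cdot\nabla\zeta-(R\cdot\nu)(\nu\cdot\nabla\zeta)$. It equals $R\cdot\nabla\zeta$ on $K'$ and vanishes almost everywhere on $K\setminus K'$. Using \eqref{eq.Rv}, we get
$$\int_{\R^d}(R\cdot\nabla\zeta)\,|\nabla v|^2\dd x+\lambda\int_{K'}R\cdot\nabla\zeta\dd\Hm=0.$$
Thus the measure $|\nabla v|^2\dd x+\lambda\Hm|_{K'}$ is invariant under the group $SO(n)$ of rotations about the axis. So is its singular part, and the support $K_0\subset K$ of $\Hm|_{K'}$ is a set of revolution.

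Let $\bar u$ be the average of the functions $u\circ Q$, $Q\in SO(n)$. Outside $K_0$ and the axis, the radial and vertical derivatives of $u$ have no singular part. Since $\bar u$ has no angular derivatives, it is of class $H^1_{\rm loc}$ there. By \eqref{eq.Rv}, $\nabla\bar u$ is the average of the fields $\nabla(u\circ Q)$. The axis is $\Hm$-null, so $\bar u\in\U$ and $K_{\bar u}\subset K_0$. Formula \eqref{eq.E} with an axisymmetric field gives $\ell(\bar u)=\ell(u)$, and convexity gives $F(\bar u)\ge F(u)$. By \eqref{eq.cstar}, $\bar u$ is extremal and $A(\bar u)=\Hm(K)$. Hence $K_{\bar u}=K_0=K$.\medskip

\noindent\textit{Step 2. The set $K$ meets the axis.} By Step 1 we may assume that $u$ is axisymmetric. Suppose that $K\subset\{r>r_0\}$ for some $r_0>0$. We close the hole by means of the map
$$T(x',z)=\Big(s(r)\frac{x'}r,\,z\Big),\qquad s(r)=(r^n+r_0^n)^{1/n},\qquad 0<s'<1.$$
It is a volume preserving diffeomorphism from $\{r>0\}$ onto $\{r>r_0\}$. Let $\tilde u=u\circ T$.

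The inverse map $T^{-1}$ transforms the oriented area element $(\nu_re_r+\nu_ze_d)\dd\Hm$ of $K$ into $(s'\nu_re_r+\nu_ze_d)\dd\Hm$. Also $|\nabla\tilde u|\le|\nabla u|\circ T$, since $u$ is axisymmetric. Consequently $\tilde u\in\U$, and
$$A(\tilde u)\le A(u),\qquad\ell(\tilde u)=\ell(u),\qquad\int_{\R^d}|\nabla\tilde u|^2\dd x\le\int_{\{r>r_0\}}|\nabla u|^2\dd x.$$
By \eqref{eq.cstar}, $\nabla u$ vanishes in the cylinder $\{r<r_0\}\subset W$. Then $u$ is constant in $W$, and Lemma \ref{lem.split}(i) gives $F(u)\le0$, a contradiction.\medskip

\noindent\textit{Step 3. The set $K$ is a horizontal disc.} Here $d\ge2$. The profile $P$ of $K$ is compact and connected, and it meets the axis. We use the following estimate, whose proof is postponed to Section \ref{sec.cap}.

\begin{proposition}\label{prop.cap}
If $P\subset\overline\Pi$ is compact, connected, and meets the axis, then
$$\capa(P)\le d\,\kappa\int_Pr^n\dd\Hm^1.$$
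\end{proposition}

Define $R_*$ by $\Hm(K)=b_nR_*^n$. The axis carries no area; for $d=2$ this follows from Lemma \ref{lem.refl}. The coarea formula therefore gives $\int_Pr^{n-1}\dd\Hm^1=R_*^n/n$. Let $\rho=\max_Pr$. The coordinate $r$ maps $P$ onto $[0,\rho]$, so the image of $\Hm^1|_P$ under $r$ dominates Lebesgue measure on $[0,\rho]$. Hence
$$\int_Pr^{n-1}(\rho-r)\dd\Hm^1\ge\int_0^\rho r^{n-1}(\rho-r)\dd r=\frac{\rho^d}{nd},$$
and so
\begin{equation}\label{eq.young}
\int_Pr^n\dd\Hm^1\le\frac{\rho R_*^n}n-\frac{\rho^d}{nd}\le\frac{R_*^d}d.
\end{equation}
The last inequality is strict unless $\rho=R_*$. Combining \eqref{eq.PW}, Proposition \ref{prop.cap}, \eqref{eq.kappa} and \eqref{eq.young}, we obtain
$$c^*\Hm(K)^p=F(u)\le d\,m_d\int_Pr^n\dd\Hm^1\le m_dR_*^d=c_d\Hm(K)^p.$$
Since $c^*\ge c_d$, we conclude that $c^*=c_d$ and $\rho=R_*$.

The image of $\Hm^1|_{P\cap\Pi}$ under $r$ is then exactly Lebesgue measure on $(0,R_*]$, so $\Hm^1(P\cap\Pi)=R_*$. In particular $P$ has finite length, and is therefore arcwise connected \cite[Lemma~3.12]{Falconer}. Take an arc of $P$ which starts on the line $r=R_*$ and stops when it first reaches the axis. Its length is at most $R_*$, so it is a horizontal segment. Thus $K$ contains a horizontal disc of area $\Hm(K)$. Being the support of $\Hm|_K$, it equals this disc.\medskip

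\noindent\textit{Step 4. Conclusion.} We prove the following statement by downward induction on $k$: if an extremal function $u$ is even in $x_1,\dots,x_k$, its crack is a horizontal disc, and $c^*=c_d$. The case $k=n$ has just been treated.

Let $k<n$. After a translation in the direction $e_{k+1}$, the hyperplane $\{x_{k+1}=0\}$ bisects $K_u$. The functions $u^\pm$ are extremal and even in $x_1,\dots,x_{k+1}$. So $c^*=c_d$, and their cracks are horizontal discs. The complement of two such discs is connected, and $u^+=u^-$ near infinity. By analyticity $u^+=u^-$ almost everywhere, that is, $u=u^+$. This completes the induction.

By the case $k=0$ and Proposition \ref{prop.exist}, we have
\begin{equation}\label{eq.final}
F(u)\le c_dA(u)^p\qquad\text{for all }u\in\U,
\end{equation}
and every extremal crack is a horizontal disc. By rotation and homogeneity we may take $\xi=e_d$ in (i). The inequality then follows from \eqref{eq.MF}. If equality holds, the maximizer given by Lemma \ref{lem.confined} with $C=K$ and $a=\Hm(K)$ is extremal and has area $\Hm(K)$. So $K$ contains a horizontal disc of full measure. The converse follows from the monotonicity of $M$.

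For (ii), we may assume by truncation that $u$ is bounded, and by rotation that $\int\nabla u$ is vertical. We apply \eqref{eq.final} to $tu$ and optimize over $t\in\R$. The constant is optimal by \eqref{eq.M} for the disc.
\end{proof}

\begin{remark}\label{rem.tip}
Let $d=2$ and $\zeta=x_1+iz$. Theorem \ref{th.main} implies the result of \cite{BD} that the cracktip $v_\infty={\rm Im}\sqrt\zeta$ minimizes $\int|\nabla v|^2+\frac\pi2\Hm^1(J_v)$ under compactly supported perturbations. Indeed, let $v_R={\rm Im}\sqrt{\zeta(1+\zeta/R)}$, so that $\sqrt R\,v_R$ is the total potential of the extremal segment $[-R,0]$. Let $\tilde v$ be a locally bounded competitor for $v_\infty$ in $B_1$, which changes the length of the crack by $\delta$. Let $\chi$ be smooth, with $\chi=0$ in $B_1$ and $\chi=1$ outside $B_2$, and put $\tilde v_R=\tilde v+\chi(v_R-v_\infty)$. By \eqref{eq.diff} and \eqref{eq.final},
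$$R\int_{B_2}\big(|\nabla v_R|^2-|\nabla\tilde v_R|^2\big)\dd x\le\frac\pi4\big((R+\delta)^2-R^2\big).$$
Dividing by $R$ and letting $R\to\infty$, we get $\int_{B_1}(|\nabla v_\infty|^2-|\nabla\tilde v|^2)\le\frac\pi2\delta$. Other balls follow by scaling.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A sharp bound for the capacity of a connected profile}\label{sec.cap}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent This section is devoted to Proposition \ref{prop.cap}. The idea is to grow the profile from the axis, and to show that its capacity never increases faster than that of a horizontal segment whose tip is at the same distance from the axis. We replace the condition $w=1$ by a scale invariant Robin condition. The rate of increase is then controlled by the value of a continuous function, and no analysis of tip singularities is needed.

\subsection{Robin potentials in the hyperbolic plane}

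We equip $\Pi$ with the hyperbolic metric $r^{-2}({\rm d}r^2+{\rm d}z^2)$. Its distance $\varrho$ satisfies
$$\cosh\varrho(x,y)=1+\frac{|x-y|^2}{2r_xr_y},\qquad\Big|\log\frac{r_x}{r_y}\Big|\le\varrho(x,y).$$
Let $\mu$ be a finite positive measure on $\Pi$. Its \emph{potential} $U_\mu$ is the Newtonian potential of the corresponding axisymmetric measure on $\R^{d+2}$, normalized so that $-\dv(r^d\nabla U_\mu)=\mu$. Two points of $\R^{d+2}$ lying over $x$ and $y$, whose horizontal components make an angle $\phi$, are at squared distance $2r_xr_y(\cosh\varrho(x,y)-\cos\phi)$. Therefore
\begin{equation}\label{eq.kernel}
U_\mu(x)=\int_\Pi\frac{g(\varrho(x,y))}{(r_xr_y)^{d/2}}\dd\mu(y),\qquad g(t)=c\int_0^\pi\frac{\sin^{d-1}\phi}{(\cosh t-\cos\phi)^{d/2}}\dd\phi,
\end{equation}
where $c>0$ depends only on $d$. The function $g$ is positive and decreasing, with a logarithmic singularity at $0$.

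By a \emph{polygon} we mean a connected set $Q$ made of one horizontal segment $L_0$ issued from the axis and of finitely many closed segments contained in $\Pi$. Fix $k>0$, and let
$$C_k(Q)=\min_{w\in V}\left\{\int_\Pi r^d|\nabla w|^2\dd r\dd z+k\int_Qr^n(1-w)^2\dd\Hm^1\right\}\le\capa(Q).$$
The minimizer $w_Q$ is unique, and $0\le w_Q\le1$ by truncation. It is the potential of the measure $kr^n(1-w_Q)\Hm^1|_Q$, and so it is continuous in $\Pi$. Both terms of the energy are homogeneous of degree $d$ under dilations. The problem is thus invariant under dilations and vertical translations, with the same value of $k$.

Let $Q_*=[0,1]\times\{0\}$, and set
$$h(r)=1-w_{Q_*}(r,0)\quad(r>0),\qquad\eta_k(t)=\max_{0\le s\le t}e^{ds}h(e^s).$$
Using $w_{Q_*}$ as a test function for the segment $\rho Q_*$, with $\rho<1$, we find
$$k\int_\rho^1r^nh(r)^2\dd r\le(1-\rho^d)\,C_k(Q_*)\le(1-\rho^d)\,\kappa.$$
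Dividing by $1-\rho$ and letting $\rho\to1$ yields
\begin{equation}\label{eq.tip}
\lim_{t\to0}\,k\,\eta_k(t)^2=k\,h(1)^2\le d\,\kappa.
\end{equation}

The next lemma is our analogue of Beurling's projection theorem.

\begin{lemma}\label{lem.beurling}
Let $Q$ be a polygon and let $y_0\in Q\cap\Pi$. Then $1-w_Q(x)\le\eta_k(\varrho(x,y_0))$ for all $x\in\Pi$.
\end{lemma}

\begin{proof}
By invariance we may assume $y_0=(1,0)$. Put $Z(s)=e^{-ds/2}h(e^{-s})\ge0$ for $s\in\R$. Formula \eqref{eq.kernel} for $w_{Q_*}$ at the point $(e^{-t},0)$ reads
\begin{equation}\label{eq.WH}
Z(t)=e^{-dt/2}-k\int_0^\infty g(|t-s|)Z(s)\dd s,\qquad t\in\R.
\end{equation}

There is a path in $Q$ from $y_0$ to the axis. For $s\ge0$, let $y(s)$ be its first point at hyperbolic distance $s$ from $y_0$. The map $s\mapsto y(s)$ is Borel, and it has the left inverse $\varrho(\cdot,y_0)$, which is $1$-Lipschitz for the hyperbolic metric. Hence the image of ${\rm d}s$ under $y$ is at most the hyperbolic length $r^{-1}\Hm^1|_Q$.

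Let $\mu$ be the image under $y$ of the finite measure $k\,r_{y(s)}^{d/2}Z(s)\dd s$ on $[0,\infty)$, and let $\tilde w=U_\mu$. By \eqref{eq.kernel},
$$r_x^{d/2}\big(1-\tilde w(x)\big)=r_x^{d/2}-k\int_0^\infty g\big(\varrho(x,y(s))\big)Z(s)\dd s.$$
Let $t=\varrho(x,y_0)$. Then $e^{-t}\le r_x\le e^t$ and $|t-s|\le\varrho(x,y(s))\le t+s$. As $g$ is decreasing, \eqref{eq.WH} gives
\begin{equation}\label{eq.sandwich}
Z(t)\le r_x^{d/2}\big(1-\tilde w(x)\big)\le Z(-t).
\end{equation}

The left inequality shows that $\tilde w\le1$, so $\mu$ has finite energy and $\tilde w\in V$. Applied at the points $x=y(s)$, it also shows that
$$\mu\le k\,r^n(1-\tilde w)\,\Hm^1|_Q.$$
We test the equations for $\tilde w$ and $w_Q$ with $\varphi=(\tilde w-w_Q)_+$, and obtain
$$\int_\Pi r^d|\nabla\varphi|^2\dd r\dd z\le k\int_Qr^n(w_Q-\tilde w)\,\varphi\dd\Hm^1\le0.$$
Thus $\tilde w\le w_Q$. The right inequality in \eqref{eq.sandwich} now gives $1-w_Q(x)\le r_x^{-d/2}Z(-t)\le e^{dt}h(e^t)$.
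\end{proof}

\subsection{Proof of Proposition \ref{prop.cap}}

We may assume that $\int_Pr^n\dd\Hm^1$ is finite.\medskip

\noindent\textit{Step 1. Every polygon satisfies}
\begin{equation}\label{eq.poly}
C_k(Q)\le d\,\kappa\int_Qr^n\dd\Hm^1.
\end{equation}
For $Q=L_0$ this follows from \eqref{eq.kappa}. In general, fix $t>0$, and cut the rest of $Q$ into non overlapping segments $L_1,\dots,L_N$ of hyperbolic diameter at most $t$. We order them so that each $Q_i=L_0\cup\dots\cup L_i$ is connected. Use $w_{Q_{i-1}}$ as a test function for $Q_i$, and apply Lemma \ref{lem.beurling} with $y_0\in Q_{i-1}\cap L_i$:
$$C_k(Q_i)-C_k(Q_{i-1})\le k\int_{L_i}r^n(1-w_{Q_{i-1}})^2\dd\Hm^1\le k\,\eta_k(t)^2\int_{L_i}r^n\dd\Hm^1.$$
We sum over $i$ and let $t\to0$. Then \eqref{eq.tip} yields \eqref{eq.poly}.\medskip

\noindent\textit{Step 2. Approximation of $P$.} Let $P\subset\{|z|\le z_0\}$. For $\e>0$, put
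$$P_\e=(P\cap\{r\ge\e\})\cup(\{\e\}\times[-z_0,z_0]).$$
This compact set has finite length. It is connected: it is the union of the vertical segment and of the image of $P$ under $(r,z)\mapsto(\max(r,\e),z)$, and these two connected sets intersect. Any two of its points are therefore joined by a rectifiable arc \cite[Lemma~3.12]{Falconer}.

Fix $t>0$, and choose a finite subset of $P_\e$ from which every point of $P_\e$ is at hyperbolic distance less than $t$. We join these points to $(\e,0)$ one after the other within $P_\e$, stopping each arc when it first meets the previous ones. We replace the arcs by fine inscribed broken lines having all junction points among their vertices, and we add $L_0=[0,\e]\times\{0\}$. The result is a polygon $Q$ such that $\varrho(x,Q\cap\Pi)<t$ for all $x\in P_\e$, and
$$\int_Qr^n\dd\Hm^1\le\int_Pr^n\dd\Hm^1+2z_0\e^n+\e^d+t.$$

By Lemma \ref{lem.beurling}, $w_Q\ge1-\eta_k(t)$ near $P_\e$. By \eqref{eq.tip}, $\eta_k(t)<1$ if $k$ is large and $t$ is small. Then $\capa(P_\e)\le(1-\eta_k(t))^{-2}C_k(Q)$. We use \eqref{eq.poly}, let $t\to0$, and then let $k\to\infty$. This gives
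$$\capa(P_\e)\le d\,\kappa\Big(\int_Pr^n\dd\Hm^1+2z_0\e^n+\e^d\Big).$$
Finally, $\capa(P)\le\capa(P_\e)+\capa([0,\e]\times[-z_0,z_0])$. The last term tends to $0$ with $\e$, because a segment has zero capacity in $\R^{d+2}$. This proves the proposition, and completes the proof of Theorem \ref{th.main}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Imposing Neumann conditions on a ``small set'' of given area}\label{sec.small}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent We return to problem \eqref{eq.pb}. As in \cite{BDV}, the defects are kept away from the interface $\Sigma$. They must also be prevented from insulating the source. We therefore fix a non empty compact set $S\subset\overline\Omega\setminus\Sigma$, and assume that
\begin{equation}\label{eq.assum}
\Omega\setminus S\text{ is connected},\qquad\Gamma_D\not\subset S,\qquad f\in C_c^\infty(\Omega\setminus S).
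\end{equation}
We consider arbitrary compact sets $\omega_\e$ such that
\begin{equation}\label{eq.area}
\omega_\e\subset S,\qquad\Hm(\omega_\e)\le\Hm(\D_\e)=b_n\e^n.
\end{equation}

Let $V_\e$ be the space of bounded functions of $H^1(\Omega\setminus\omega_\e)$ that vanish on $\Gamma_D\setminus\omega_\e$. By definition, $u_\e$ minimizes $\int_\Omega(\gamma|\nabla u|^2-2fu)$ over $V_\e$. By \eqref{eq.assum} and Poincar\'e's inequality, $\|\nabla u\|_{L^2}$ controls the $L^2$ norm of $u$ near $\supp f$, uniformly in $\omega_\e$. As in Lemma \ref{lem.confined}, we may make a minimizing sequence solve the equation near $\supp f$, and then truncate it. Hence a minimizer exists, and it can be chosen bounded independently of $\omega_\e$. Its gradient is unique.

Set
$$w_\e=u_\e-u_0,\qquad\Delta_\e=\int_\Omega fw_\e\dd x,\qquad\Lf(\varphi)=\int_\Omega(f\varphi-\gamma\nabla u_0\cdot\nabla\varphi)\dd x.$$
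Thus $\Delta_\e$ is the change in compliance. We have $\int\gamma\nabla w_\e\cdot\nabla\varphi=\Lf(\varphi)$ for $\varphi\in V_\e$. Both sides vanish on the space $H^1_{\Gamma_D}(\Omega)$ of $H^1$ functions with zero trace on $\Gamma_D$, and in particular for $\varphi=u_0$. It follows that
\begin{equation}\label{eq.Delta}
\Delta_\e=\Lf(w_\e)=\int_\Omega\gamma|\nabla w_\e|^2\dd x=\max_{\varphi\in V_\e}\Big(2\Lf(\varphi)-\int_\Omega\gamma|\nabla\varphi|^2\dd x\Big).
\end{equation}
Finally, we introduce the upper semicontinuous function on $S$
$$\Theta(y)=\vartheta(y)\,\gamma(y)|\nabla u_0(y)|^2,\qquad\vartheta(y)=\begin{cases}2^{1/(d-1)}&\text{if }y\in\Gamma_N,\\1&\text{otherwise.}\end{cases}$$

\subsection{Some preliminary estimates}

We start with a local version of \eqref{eq.sbv}. For $\varphi\in SBV(\Omega)$, let
$$A_D(\varphi)=\Hm(J_\varphi)+\Hm(\{x\in\Gamma_D,\ \varphi(x)\ne0\}).$$

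\begin{lemma}\label{lem.local}
Let $y\in S$ and $\eta>0$. There is an open neighborhood $O$ of $y$ in $\R^d$ such that
$$\Lf(\varphi)^2\le c_d\,(\Theta(y)+\eta)\,A_D(\varphi)^p\int_\Omega\gamma|\nabla\varphi|^2\dd x$$
for every bounded $\varphi\in SBV(\Omega)$, with $\nabla\varphi\in L^2$ and $A_D(\varphi)<\infty$, which vanishes outside a compact subset of $O$.
\end{lemma}

\begin{proof}
Call a field $\sigma$ \emph{admissible} if it is smooth and divergence free in $\overline\Omega$ near $y$, is tangent to $\partial\Omega$ if $y\in\Gamma_N$, and has $\sigma(y)$ normal to $\partial\Omega$ if $y\in\Gamma_D$. The current $\gamma\nabla u_0$ is admissible, and $f$ vanishes near $y$. So it suffices to show that, for admissible $\sigma$, any $\eta'>0$, and $O$ small enough,
\begin{equation}\label{eq.sigma}
\Big|\int_\Omega\sigma\cdot\nabla\varphi\dd x\Big|\le(c_d\vartheta(y))^{1/2}\,(|\sigma(y)|+\eta')\,A_D(\varphi)^{p/2}\|\nabla\varphi\|_{L^2}.
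\end{equation}

Assume first that $\sigma(y)\ne0$. We normalize so that $y=0$ and $\sigma(0)=e_d$, and so that $e_1$ is the inner normal at $0$ if $0\in\Gamma_N$. Let $N$ be the hypersurface $\Gamma_D$ if $0\in\Gamma_D$, and $\{z=0\}\cap\overline\Omega$ otherwise. Choose a local parametrization $\psi(x')$ of $N$, tangent to the identity at $0$, which is defined for $x_1\ge0$ in the case $0\in\Gamma_N$. After reparametrizing the variable $x_1$, we may assume that the flux of $\sigma$ through $N$ corresponds to the measure ${\rm d}x'$.

Let $\Psi(x',z)$ be the flow of $\sigma$ at time $z$, starting from $\psi(x')$. This is a volume preserving local diffeomorphism, with $\nabla\Psi(0)={\rm Id}$ and $\partial_z\Psi=\sigma\circ\Psi$. Hence
$$\int_\Omega\sigma\cdot\nabla\varphi\dd x=\int e_d\cdot\nabla(\varphi\circ\Psi)\dd x.$$
If $y\in\Omega$, we apply \eqref{eq.sbv} to $\varphi\circ\Psi$. If $y\in\Gamma_D$, this function lives on one side of $\{z=0\}$, and we first extend it by zero. If $y\in\Gamma_N$, it lives in $\{x_1>0\}$, and we first extend it evenly. This doubles $\int e_d\cdot\nabla(\varphi\circ\Psi)$, the area and the Dirichlet integral, and so produces the factor $2^{p-1}=\vartheta(y)$. In each case, $\Psi$ changes areas and Dirichlet integrals by factors close to $1$ when $O$ is small. This proves \eqref{eq.sigma}.

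If $\sigma(y)=0$, we write $\sigma=(\sigma+t\tau)-t\tau$, where $t$ is small and $\tau$ is admissible with $\tau(y)\ne0$. If $y\in\Gamma_N$ and $\partial\Omega$ is locally the graph $x_1=\phi(x_2,\dots,x_n,z)$, one can take $\tau=e_d+(\partial_z\phi)e_1$. In the other cases a constant field will do.
\end{proof}

To combine these local estimates with a partition of unity, we need $w_\e$ to be negligible in $L^2$ compared with its gradient. This may fail when $\omega_\e$ nearly encloses a cavity. The next lemma corrects the defect at the price of a negligible amount of additional area.

\begin{lemma}\label{lem.saw}
Assume that $\Delta_\e\ge c\,\e^d$ along a sequence $\e\to0$, for some $c>0$. Then $\Delta_\e\to0$. Moreover, for every $t>0$ there are functions $\tilde w_\e\in SBV(\Omega)$ such that:
\begin{enumerate}[(i)]
\item $\nabla\tilde w_\e=\nabla w_\e$ and $|\tilde w_\e|\le|w_\e|$; and on any given compact subset of $\overline\Omega\setminus S$, $\tilde w_\e=w_\e$ for small $\e$;
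\item $\Hm(J_{\tilde w_\e}\setminus\omega_\e)=o(\Delta_\e^{1/p})$;
\item $\limsup_{\e\to0}\Delta_\e^{-1}\int_\Omega\tilde w_\e^2\dd x\le Ct^2$, with $C$ independent of $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_\e=w_\e/\sqrt{\Delta_\e}$, whose gradient is bounded in $L^2$, and let $\mu_\e(T)=|\{|g_\e|>T\}|$. We apply the Sobolev inequality $\|\phi\|_{L^p(\Omega)}\le C(|D\phi|(\Omega)+\int_{\Gamma_D}|\phi|)$ to $\phi=\min((|g_\e|-T)_+,T)$. This gives
$$T\mu_\e(2T)^{1/p}\le C\big(\mu_\e(T)^{1/2}+T\e^n\big).$$
Since $\mu_\e\le|\Omega|$, Young's inequality yields $\mu_\e(2T)\le\frac1{32}\mu_\e(T)+C(T^{-2p}+\e^d)$. As $2^{2p}\le16$, iteration leads to
\begin{equation}\label{eq.tail}
\mu_\e(T)\le C\,(T^{-2p}+\e^d),\qquad T>0.
\end{equation}

The truncations $g_\e^T$ of $g_\e$ at the levels $\pm T$ are bounded in $BV(\Omega)$. Their jump parts and their traces on $\Gamma_D$ tend to $0$, and $\|\nabla g_\e-\nabla g_\e^T\|_{L^1}\le C\mu_\e(T)^{1/2}$. In view of \eqref{eq.tail}, every subsequence of $g_\e$ has a further subsequence which converges in measure to some $g_0\in H^1_{\Gamma_D}(\Omega)$, with $\nabla g_\e\to\nabla g_0$ weakly in $L^2$. Since $\int\gamma\nabla g_\e\cdot\nabla g_0=0$, we have $g_0=0$. So $g_\e\to0$ in measure.

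The functions $w_\e$ and the numbers $\Delta_\e$ are uniformly bounded. Hence $w_\e\to0$ in $L^2(\Omega)$, and $\Delta_\e\to0$. Away from $S$, $w_\e$ satisfies the homogeneous equation and boundary conditions. De Giorgi's local estimate then shows that $w_\e\to0$ locally uniformly in $\overline\Omega\setminus S$.

For $s\in(t,2t)$, set
$$\tilde w_\e=w_\e-t\sum_{j\ge0}\big(\mathbf 1_{\{w_\e>s+jt\}}-\mathbf 1_{\{w_\e<-s-jt\}}\big).$$
The sum is finite, and $|\tilde w_\e|\le\min(|w_\e|,2t)$. Consider the sum of the perimeters in $\Omega\setminus\omega_\e$ of all these level sets. By the coarea formula and \eqref{eq.tail}, its mean over $s\in(t,2t)$ equals
$$\frac1t\int_{\{|w_\e|>t\}}|\nabla w_\e|\dd x\le\frac Ct\,\Delta_\e^{1/2}\mu_\e\big(t\Delta_\e^{-1/2}\big)^{1/2}\le C_t\,\Delta_\e.$$
Since $p>1$, a suitable choice of $s$ gives (i) and (ii). Finally, for any $T_0>0$,
$$\frac1{\Delta_\e}\int_\Omega\tilde w_\e^2\dd x\le\int_0^{2t/\sqrt{\Delta_\e}}2T\mu_\e(T)\dd T\le\int_0^{T_0}2T\mu_\e(T)\dd T+CT_0^{2-2p}+Ct^2\frac{\e^d}{\Delta_\e}.$$
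Letting $\e\to0$ and then $T_0\to\infty$ proves (iii).
\end{proof}

\subsection{The worst case formula}

\begin{theorem}\label{th.worst}
Assume \eqref{eq.assum}. Then, as $\e\to0$, uniformly over all compact sets $\omega_\e$ satisfying \eqref{eq.area},
\begin{equation}\label{eq.upper}
0\le\int_\Omega f(u_\e-u_0)\dd x\le m_d\,\e^d\max_S\Theta+o(\e^d).
\end{equation}
Conversely, let $y\in\Omega\cup\Gamma_N$ be an interior point of $S$ relative to $\overline\Omega$. Let $\omega_\e$ be the intersection of $\overline\Omega$ with a disc centered at $y$ and orthogonal to $\nabla u_0(y)$, whose radius is chosen so that $\Hm(\omega_\e)=b_n\e^n$. Then
\begin{equation}\label{eq.lower}
\int_\Omega f(u_\e-u_0)\dd x\ge m_d\,\e^d\,\Theta(y)+o(\e^d).
\end{equation}
\end{theorem}

The coefficient in \eqref{eq.upper} is therefore exact whenever $\max_S\Theta$ is the supremum of $\Theta$ over such points $y$. This holds, for instance, if $S$ is cut out of $\overline\Omega$ by a smooth hypersurface transversal to $\partial\Omega$.

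\begin{proof}
\textit{We first prove \eqref{eq.upper}.} It suffices to consider a sequence $\e\to0$ along which $\Delta_\e\ge c\,\e^d$ for some $c>0$. We may assume that the measures $(b_n\e^n)^{-1}\Hm|_{\omega_\e}$ converge weakly to a measure $\alpha$, whose mass is at most $1$.

Fix $\eta>0$. Choose a grid of closed cubes with $\alpha$-null faces, so fine that each cube meeting $S$ lies in one of the neighborhoods of Lemma \ref{lem.local}. Mollifying the indicator functions of the cubes at a small enough scale, we obtain a finite partition of unity $(\chi_i)$ on $\overline\Omega$ such that
$$\sum_i\alpha(\supp\chi_i)<1+\eta,$$
and such that each set $\supp\chi_i$ either lies in one of these neighborhoods or avoids $S$.

Fix $t>0$, and let $\tilde w_\e$ be given by Lemma \ref{lem.saw}. For small $\e$, property (i) yields $\Delta_\e=\Lf(\tilde w_\e)=\sum_i\Lf(\chi_i\tilde w_\e)$. If $\supp\chi_i$ avoids $S$, then $\chi_i\tilde w_\e\in H^1_{\Gamma_D}(\Omega)$, and the corresponding term vanishes. By Lemma \ref{lem.local}, the Cauchy--Schwarz inequality and the fact that $p\ge1$,
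$$\Delta_\e^2\le c_d\,\big(\max_S\Theta+\eta\big)\Big(\sum_iA_D(\chi_i\tilde w_\e)\Big)^p\sum_i\int_\Omega\gamma|\nabla(\chi_i\tilde w_\e)|^2\dd x.$$
By (i) and (ii), the first sum is at most $(1+\eta)b_n\e^n+o(\Delta_\e^{1/p})$. Since $\sum_i\chi_i^2\le1$, properties (i) and (iii) bound the second sum by $(1+C_\eta t)^2\Delta_\e$ for small $\e$. We divide by $\Delta_\e$, take the power $1/p$, and absorb the term $o(\Delta_\e^{1/p})$. As $c_db_n^p=m_d$, this gives
$$\limsup_{\e\to0}\e^{-d}\Delta_\e\le m_d\,\big(\max_S\Theta+\eta\big)(1+\eta)^p(1+C_\eta t)^2.$$
It remains to let $t\to0$, and then $\eta\to0$.\medskip

\noindent\textit{We now prove \eqref{eq.lower}.} We may assume that $\nabla u_0(y)$ is a positive multiple of $e_d$. Let $\rho$ be the radius of the disc. Let $\phi\in\U$ have compact support, with $K_\phi\subset\D_1$ and $F(\phi)$ close to $m_d$. By Appendix \ref{app.disc} we can take $\phi$ axisymmetric. We insert
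$$\varphi(x)=-|\nabla u_0(y)|\,\rho\,\phi\Big(\frac{x-y}\rho\Big)$$
into \eqref{eq.Delta}. If $y\in\Omega$, then $\rho=\e$, and we get $\Delta_\e\ge\gamma(y)|\nabla u_0(y)|^2F(\phi)\rho^d+o(\e^d)$. If $y\in\Gamma_N$, then $e_d$ is tangent to $\partial\Omega$ at $y$. We get one half of this quantity, with $\rho\sim2^{1/n}\e$. In both cases \eqref{eq.lower} follows.
\end{proof}

\begin{remark}
Theorem \ref{th.worst} ranks small defects of equal area, placed in fields of equal strength. The most harmful one is a half-disc standing on the insulated boundary $\Gamma_N$, across the current. It exceeds the worst interior defect, the full disc, by the factor $2^{1/(d-1)}$. By odd reflection, a disc lying on a flat part of $\Gamma_D$ has half the effect of an interior disc. Its coefficient $m_d/2$ equals $\pi/2$ for $d=2$, in agreement with \cite[Th.~6.1]{BDV}. For $d=3$ it equals $4/3$; the value $1/3$ in the arXiv version of that theorem comes from a missing factor $4$ in the equilibrium distribution quoted there.
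\end{remark}

For a uniform background field, no smallness assumption is needed.

\begin{corollary}\label{cor.size}
Let $|\xi|=1$, and let $\omega\subset\overline\Omega$ be any compact set with $\Hm^{d-1}(\omega)<\infty$. Let
$$\delta W=|\Omega|-\inf\Big\{\int_{\Omega\setminus\omega}|\nabla v|^2\dd x,\quad v\in H^1(\Omega\setminus\omega),\ v=\xi\cdot x\text{ on }\partial\Omega\setminus\omega\Big\}$$
be the drop in dissipated power caused by $\omega$. Then
$$\Hm^{d-1}(\omega)\ge\Big(\frac{\delta W}{c_d}\Big)^{\frac{d-1}d},$$
and the constant is optimal for every $\Omega$.
\end{corollary}

\begin{proof}
The function $u=\xi\cdot x-v$, extended by zero, is admissible in \eqref{eq.M}, and $1-|\nabla v|^2=2\xi\cdot\nabla u-|\nabla u|^2$ in $\Omega$. Hence $\delta W\le M(\omega)\xi\cdot\xi$, and Theorem \ref{th.main} applies. Small interior discs show that the constant is optimal, as in the proof of \eqref{eq.lower}.
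\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusion and future directions}\label{sec.concl}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent The flat disc is the usual model of a small insulating defect because its field is explicit. We have shown that it is also the extreme case: no other set of the same area, however curved or fragmented, releases as much energy in a uniform field. Several questions remain open.
\begin{itemize}
\item Our results concern the scalar equation, which includes antiplane elasticity. We do not know whether the penny-shaped crack is the worst one for the Lam\'e system under uniform tension. The interaction between two pieces of a crack is then no longer harmonic.
\item Theorem \ref{th.main} gives the optimal bound for the largest eigenvalue of $M(K)$. A description of all the tensors $M(K)$ of cracks with given area would sharpen Corollary \ref{cor.size} when several measurements are available.
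\item One would like a quantitative form of \eqref{eq.main}, extending to curved cracks the stability known for flat ones \cite{GNR}.
\end{itemize}

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Equilibrium potentials of the disc}\label{app.disc}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent We recall the two classical computations behind \eqref{eq.const} and \eqref{eq.kappa}.\medskip

\noindent\textit{The polarization.} By Getoor's formula \cite{Getoor}, the function
$$\phi(x')=\alpha\,(1-r^2)_+^{1/2},\qquad\alpha=\frac{\Gamma(n/2)}{\sqrt\pi\,\Gamma(d/2)},$$
satisfies $(-\Delta)^{1/2}\phi=1$ in the unit ball of $\R^n$. Let $u$ be odd in $z$, and equal to the harmonic extension of $-\phi$ for $z>0$. Then $u$ is harmonic outside $\D_1$, and $\partial_zu=1$ on both faces of $\D_1$. Hence it attains the supremum in \eqref{eq.MF} for $K=\D_1$, and
$$F(u)=\ell(u)=2\int_{\R^n}\phi\dd x'=\alpha\,|B_1|=m_d.$$
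In particular $m_2=\pi$ and $m_3=8/3$.\medskip

\noindent\textit{The capacity.} Let $\lambda\ge0$ be the oblate spheroidal coordinate, defined by $\frac{r^2}{1+\lambda}+\frac{z^2}\lambda=1$, and let ${\rm B}$ be Euler's beta function. The capacitary potential of the unit $(d+1)$-dimensional disc in $\R^{d+2}$ is
$$w=\frac1{{\rm B}(\frac12,\frac d2)}\int_\lambda^\infty\frac{{\rm d}s}{s^{1/2}(1+s)^{(d+1)/2}}.$$
Its Dirichlet integral equals its flux at infinity, which is $2|\mathbb S^{d+1}|/{\rm B}(\frac12,\frac d2)$. Dividing by $|\mathbb S^d|$, we obtain
$$\kappa=\frac{2\,{\rm B}(\frac12,\frac{d+1}2)}{{\rm B}(\frac12,\frac d2)}=\frac{2\,\Gamma(\frac{d+1}2)^2}{\Gamma(\frac d2)\,\Gamma(\frac d2+1)}=\frac{n\,m_d}{b_n}.$$

\end{document}
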